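# Explicit vanishing lines for the continuous homotopy fixed points of Lubin–Tate spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime, every height and every closed subgroup of the Morava stabilizer group, we give an explicit page at which the continuous homotopy fixed point spectral sequence of $E_n$ collapses with a horizontal vanishing line. When $p-1$ divides $n$, the longest differential for the $K(n)$-local sphere has length $p^{n/(p-1)}$ up to a factor polynomial in $n$. We also disprove the bound conjectured by Duan, Li and Shi, and we make the Hopkins–Ravenel theorem effective.

## 1. Introduction

Fix a prime $p$ and a height $n\ge1$. Let $E=E_n$ be the Lubin–Tate spectrum of the Honda formal group over $\mathbb F=\mathbb F_{p^n}$. The automorphism group of this formal group is $\mathbb S=\mathcal O_D^\times$, where $D$ is a division algebra of degree $n$ over $\mathbb Q_p$. Put $\mathbb G=\mathbb G_n=\mathbb S\rtimes\mathrm{Gal}(\mathbb F/\mathbb F_p)$.

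For each closed subgroup $G\subset\mathbb G$, the main theorem of Quick [Q] gives a strongly convergent continuous homotopy fixed point spectral sequence
$$\mathsf E_2^{s,t}=H^s_c(G;\pi_tE)\Longrightarrow \pi_{t-s}E^{hG}.\tag{1}$$
It identifies (1) with the $K(n)$-local $E$-Adams spectral sequence of the Devinatz–Hopkins spectrum $E^{hG}$ [DH]. We strengthen "strongly convergent" to collapse at an explicit page, and we determine the growth rate of that page.

Write $\otimes$ for the $K(n)$-local smash product, $\mathbf 1$ for its unit, and $I$ for the fibre of $\mathbf 1\to E$. The *exponent* $\exp(X)$ of a $K(n)$-local spectrum is the least $N$ such that $I^{\otimes N}\otimes X\to X$ is null [M2]. Put
$$e(G)=\exp(E^{hG}).$$
If $e(G)\le N$, all $N$-fold composites in the Adams tower vanish. Hence
$$\mathsf E_{N+1}=\mathsf E_\infty,\qquad \mathsf E_{N+1}^{s,*}=0\quad\text{for } s\ge N.$$
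This is called a *strong vanishing line at filtration $N$*. It holds in (1), and in the Adams spectral sequence for $[Z,E^{hG}\otimes X]_*$ for all $Z$ and $X$. Let $\ell(G)$ be the length of the longest nonzero differential in (1). Then $\ell(G)\le e(G)$.

### Previous results

The Hopkins–Ravenel theorem [R2, Ch. 8] implies that $e(G)$ is finite, but gives no value. The other treatments of continuity [Da, BD, DQ, Mo] give no value either. Apart from individual low-height computations, explicit vanishing lines were known in the following cases.

* If $G\cap\mathbb S$ has no $p$-torsion, then $\mathsf E_2^{s,*}=0$ for $s>\dim G$ (Lazard, Morava).
* For $n=p-1$, Hopkins and Miller computed (1) for finite groups (see [HMS]). Bobkova, Lachmann, Li, Lima, Stojanoska and Zhang obtained a vanishing line for $\mathbb G$ at this height [B+].
* For $p=2$, Hahn and Shi computed (1) for $G=\{\pm1\}$ [HS]. Duan, Li and Shi [DLS] proved a strong vanishing line at $|H|(2^n-1)+1$ for every finite $G$, where $H\ne1$ is a Sylow 2-subgroup of $G\cap\mathbb S$. This was lowered by 2 for $H=Q_8$ in [D+].

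Duan, Li and Shi [DLS, §1.3] ask for the vanishing line of finite groups at odd primes. At $p=2$ they conjecture a strong vanishing line for $\mathbb G$ at $n^2+N$, where $N$ is the largest of their bounds for finite subgroups. To my knowledge, no bound valid at all heights was known for $\mathbb G$ at any prime, or for a group of order $p$ at an odd prime.

### New results

Put $q=p^{n/(p-1)}$. Let $h$ be the largest order of a finite $p$-subgroup of $G\cap\mathbb S$. If $h>1$, then $p-1$ divides $n$. Define
$$\nu(G)=\begin{cases}1&\text{if } h=1,\\ h(q-1)+1&\text{if } h>1,\ p=2,\\ 2h(q-1)+1&\text{if } h>1,\ p\text{ odd.}\end{cases}$$

**Theorem A.** *For all $p$ and $n$, and every closed subgroup $G\subset\mathbb G$,*
$$e(G)\le(\dim G+1)\,\nu(G).$$

Here $\dim G\le n^2$ is the dimension of $G$ as a $p$-adic Lie group. The exponential term is necessary.

**Theorem B.** *If $G\cap\mathbb S$ contains an element of order $p$, then*
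$$p^{n/(p-1)}<\ell(G)\le e(G)\le 4n(n^2+1)\,p^{n/(p-1)}.$$

This applies to $E^{h\mathbb G}=L_{K(n)}S^0$ whenever $p-1$ divides $n$. The next theorem shows that the factor $\dim G+1$ in Theorem A cannot be replaced by an additive term $\dim G$.

**Theorem C.** *Let $p=2$ and $n\ge2$. Then $\ell(\mathbb G)\ge 3\cdot2^n-3$. In particular, the Duan–Li–Shi conjecture for $\mathbb G$ is false for every odd $n\ge5$.*

Finally, we obtain an effective form of the Hopkins–Ravenel theorem.

**Corollary D.** *The $E_n$-based Adams spectral sequence of every $E_n$-local spectrum has a strong vanishing line at filtration*
$$1+\sum_{i=1}^n(i^2+1)\,\nu(\mathbb G_i).$$

We do not determine $e(G)$ exactly. For finite groups at $p=2$, Theorem A recovers the bound of [DLS]. For $n=p-1$, the known computations are sharper. Theorem C refutes the conjectured page of collapse; it does not say which filtrations are occupied at $\mathsf E_\infty$.

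## 2. Standard facts

We write $\pi_*E=W(\mathbb F)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$, with $|u|=-2$, $v_i=u_iu^{1-p^i}$ and $u_n=1$. Put $\mathfrak m_b=(p,u_1,\dots,u_{b-1})$ for $1\le b\le n+1$. Thus $\mathfrak m=\mathfrak m_n$ is the maximal ideal. These ideals are $\mathbb G$-invariant.

**(F1) Exponents** [M2, §2]. The exponent is subadditive in cofibre sequences. It does not increase under retracts or tensor products, and it is at most 1 on $E$-modules. A module over a ring $A$ therefore has exponent at most $\exp(A)$. If $\exp(X)\le N$, then $X$ is a retract of an $N$-step extension of $E$-modules. By Hopkins–Ravenel, $\exp(\mathbf 1)<\infty$ (see [M1, §10]).

**(F2) Galois theory** [DH; Ro, §5.4; M1, §10]. There is a contravariant functor $\mathcal O$ from profinite $\mathbb G$-sets to $K(n)$-local $\mathbb E_\infty$-rings with $\mathcal O(\mathbb G/G)=E^{hG}$. It takes finite disjoint unions to products, fibre products to relative tensor products, and cofiltered limits to filtered colimits. It is the Galois correspondence on finite $\mathbb G$-sets, extended by colimits.

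If $P$ is open and normal in $G$, then $E^{hG}\simeq(E^{hP})^{hG/P}$. In particular, finite groups give the usual homotopy fixed points.

The spectral sequence (1) is also that of the Amitsur complex of $E^{hG}\to E$, whose homotopy groups are the continuous cochains. It is multiplicative. For a homomorphism $\Lambda\to G$ from a discrete group, it maps to the ordinary homotopy fixed point spectral sequence of $\Lambda$ by restriction of cochains.

**(F3) Analytic groups** [La, DDMS]. Closed subgroups and quotients of compact $p$-adic Lie groups are again such groups. One of dimension $d$ has an open normal torsion-free pro-$p$ subgroup of cohomological dimension $d$. It has finitely many conjugacy classes of finite subgroups. Its continuous cohomology with finite coefficients is finite in each degree.

**(F4) Norms** [HHR]. For a finite group $H\subset\mathbb G$, let $\mathcal D(H)$ be the $\infty$-category of $E$-modules with semilinear $H$-action. Equivalences in $\mathcal D(H)$ are detected on underlying spectra. For $K\subset H$ there is a symmetric monoidal functor
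$$\mathrm{Nm}:\mathcal D(K)\to\mathcal D(H),\qquad M\mapsto\bigotimes_{gK\in H/K}gM,$$
where the tensor product is over $E$. For a based $K$-space $Y$, it takes $E\wedge Y$ to $E\wedge\mathrm{Nm}\,Y$. Here $\mathrm{Nm}\,Y$ is the smash product of copies of $Y$ indexed by $H/K$.

**(F5) The action to first order.** In $BP_*BP$ one has
$$\eta_R(v_j)\equiv\sum_{i=0}^j v_it_{j-i}^{p^i}\pmod{(p,v_1,v_2,\dots)^2},$$
with $v_0=p$ and $t_0=1$ [R1, §4.3]. Suppose that $\gamma\in\mathbb S$ has the form $\gamma(x)=x+cx^{p^k}+\cdots$ with $c\ne0$ and $k\ge1$. Then $t_i(\gamma)\equiv0\pmod{\mathfrak m}$ for $0<i<k$, and $t_k(\gamma)$ is a unit. Hence
$$(\gamma-1)v_j\equiv(\text{unit})\cdot v_{j-k}\pmod{\mathfrak m_{j-k}+\mathfrak m^2}\qquad(k<j\le n).\tag{2}$$
For $j\le k$ we have $(\gamma-1)v_j\equiv0$ modulo $(p)+\mathfrak m^2$.

**(F6) Torsion in $\mathbb S$.** Let $\sigma\in\mathbb S$ have order $p$. Then $\mathbb Q_p(\sigma)\subset D$ has degree $p-1$, so $n=k(p-1)$ and $q=p^k$ for an integer $k$. Since $(\sigma-1)^{p-1}$ is $p$ times a unit, the endomorphism $\sigma-1$ has height $k$. So, in any coordinate,
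$$\sigma(x)=x+cx^q+\cdots,\qquad c\neq0.\tag{3}$$

Finite abelian subgroups of $D^\times$ are cyclic. A nontrivial finite $p$-subgroup of $\mathbb S$ therefore has a unique subgroup of order $p$, which is central. Such a group is cyclic or generalized quaternion. An element of order $p^r$ forces $(p-1)p^{r-1}$ to divide $n$. Thus $h\le3n/2$ for odd $p$ and $h\le4n$ for $p=2$. In all cases
$$\nu(G)\le4nq.\tag{4}$$

## 3. Finite $p$-groups

Duan, Li and Shi apply norms to known differentials for the group of order 2. The following argument also uses norms, but it needs no differentials and no knowledge of the $\mathsf E_2$-page.

**Proposition 3.1.** *If $H\subset\mathbb S$ is a finite $p$-group, then $e(H)\le\nu(H)$.*

*Proof.* We may assume $H\neq1$. Let $C=\langle\sigma\rangle$ be its subgroup of order $p$. Put $K=1$ if $p$ is odd and $K=C$ if $p=2$. Let $m=[H:K]$, so that $\nu(H)=2m(q-1)+1$.

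Let $Y=\mathbb{CP}^q$ and $V=\mathbb C$, with $K$ acting by complex conjugation when $p=2$. There is a map
$$x:E\wedge Y\to E\wedge S^V$$
in $\mathcal D(K)$ whose underlying class is a complex orientation. For $p=2$ this is the theorem of Hahn and Shi [HS] that $E$, with the action of $\{\pm1\}$, is Real oriented.

The powers $x,x^2,\dots,x^q$ give an equivalence $E\wedge Y\simeq\bigoplus_{i=1}^qE\wedge S^{iV}$ in $\mathcal D(K)$. Let $\beta:E\wedge S^{qV}\to E\wedge Y$ be the inclusion of the last summand. Thus $\langle x^i,\beta\rangle=\delta_{iq}$.

Put $X=\mathrm{Nm}\,Y$ and $V'=\mathrm{Ind}_K^HV$. Since $\sigma$ is central, its action on the space $X$ is an $H$-map $s:X\to X$. Consider the composite in $\mathcal D(H)$
$$\phi:\ E\wedge S^{qV'}\xrightarrow{\mathrm{Nm}\,\beta}E\wedge X\xrightarrow{1\wedge(s-1)}E\wedge X\xrightarrow{\mathrm{Nm}\,x}E\wedge S^{V'}.$$

*Step 1: $\phi$ is an equivalence.* Its underlying map is multiplication by an element of $\pi_*E$, which we compute. Write ${}^gx$ and ${}^g\beta$ for the classes obtained by letting $g$ act on $E$. The classes $\mathrm{Nm}\,x$ and $\mathrm{Nm}\,\beta$ are the external products of the ${}^gx$ and of the ${}^g\beta$, as $g$ runs through coset representatives. They pair to zero, since $\langle x,\beta\rangle=0$.

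If $p$ is odd, $s$ moves the factor indexed by $g$ to the factor indexed by $\sigma g=g\sigma$. If $p=2$, it acts by conjugation on each factor, and conjugation pulls $x$ back to $\pm{}^\sigma x$ because $x$ is equivariant. In both cases $\phi$ is multiplication by
$$\pm\prod_{g}g\bigl(\langle{}^\sigma x,\beta\rangle\bigr).$$
Now $\langle{}^\sigma x,\beta\rangle$ is the coefficient of $x^q$ in the expansion of ${}^\sigma x$ in powers of $x$. Modulo $\mathfrak m$, and after rescaling by $u$, that expansion is the automorphism $\sigma^{\pm1}$ of the Honda formal group. By (3), the coefficient is a unit.

*Step 2: $s-1$ factors through a short free complex.* The space $X$ is a finite $H$-complex of dimension $2qm$, and its underlying space is $(2m-1)$-connected. The map $s$ is the identity on the fixed subcomplex $X^C$. So, as a map of spectra with $H$-action, $s-1$ factors as
$$X\to F=X/X^C\xrightarrow{f}X.$$
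Every nontrivial subgroup of $H$ contains $C$, so all cells of $F$ other than the base point are free. Equivariant stable maps $H_+\wedge S^i\to X$ are null for $i<2m$. Hence $f$ is null on the $(2m-1)$-skeleton, and $s-1$ factors through $F'=F/F^{(2m-1)}$. This complex has free cells in the dimensions $2m,2m+1,\dots,2qm$. There are $\nu(H)$ such dimensions.

*Step 3.* By Steps 1 and 2, $E$ is a retract of $E\wedge S^{-V'}\wedge F'$ in $\mathcal D(H)$. So $E^{hH}$ is a retract of $(E\wedge S^{-V'}\wedge F')^{hH}$. The skeleta of $F'$ filter this spectrum in $\nu(H)$ steps. Each quotient is a finite sum of spectra
$$(E\wedge S^{-V'}\wedge H_+\wedge S^i)^{hH}\simeq\Sigma^{i-2m}E.$$
Now apply (F1). ∎

## 4. Cohomological dimension relative to finite subgroups

This section is algebraic. It adapts Serre's tensor induction argument and Smith theory. Symonds [Sy] develops these ideas for profinite groups; we prove the form we need.

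Let $P$ be a $p$-adic analytic pro-$p$ group of dimension $d$. Let $H_1,\dots,H_r$ represent its conjugacy classes of finite subgroups, and put $T=\coprod_iP/H_i$.

A *coefficient system* is a contravariant functor $M$ from profinite $P$-sets to $\mathbb F_p$-vector spaces that takes finite disjoint unions to products and cofiltered limits to filtered colimits. Kernels, cokernels and filtered colimits are formed objectwise. Put
$$\mathcal H^s(M)=H^s\bigl(M(T^{\bullet+1})\bigr).$$
These functors commute with filtered colimits and take short exact sequences to long exact sequences.

**Proposition 4.1.** *For every coefficient system $M$, we have $\mathcal H^s(M)=0$ for $s>d$.*

For a finite subgroup $H$, call $M_H=M(P/H)$ the *stalk* at $H$. It is a discrete module over $W_H=N_P(H)/H$. We use the following observation several times.

**Stalk principle.** If all these stalks vanish, then $M(S)=0$ for every $S$ with finite stabilizers. Indeed, an element of $M(S)$ vanishes on each orbit, hence on an invariant clopen neighbourhood of each orbit, hence on $S$ by compactness. Consequently a complex of coefficient systems that is exact on stalks is exact on every such $S$.

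Write $\mathrm{LC}$ for locally constant functions. For a discrete $\mathbb F_p[W_H]$-module $V$, define a coefficient system
$$R_{H,V}(S)=\mathrm{LC}(S^H,V)^{W_H}.$$
Its stalk at $H$ is $V$. Its stalk at $K$ vanishes unless $K$ contains a conjugate of $H$. Since $S^H=\mathrm{Map}_P(P/H,S)$, there is a natural map $M\to R_{H,M_H}$, which is an isomorphism on the stalk at $H$.

*Proof of Proposition 4.1.*

*Step 1: $\mathcal H^s(R_{H,V})=0$ for large $s$, uniformly in $V$.* Put $W=W_H$ and $T'=T^H$. The $W$-set $T'$ has finite stabilizers, and every finite subgroup of $W$ fixes a point of it.

Choose an open normal torsion-free subgroup $U'\subset W$ of finite cohomological dimension $d'$. The minimal injective resolution of $\mathbb F_p$ over $U'$ has length $d'$, and its terms are finite sums of copies of $\mathrm{LC}(U',\mathbb F_p)$. Let $Q^\bullet$ be the corresponding cosimplicial module under Dold–Kan. Then $Q^j\cong\mathrm{LC}(S_j,\mathbb F_p)$ for a free profinite $U'$-set $S_j$.

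Apply tensor induction from $U'$ to $W$ in each degree. This gives a cosimplicial $W$-module $B^\bullet=\bigotimes_{W/U'}Q^\bullet$ with three properties.

1. Its normalization vanishes above degree $d'[W:U']$, because it is a degreewise tensor product of $[W:U']$ copies of $Q^\bullet$.
2. We have $B^j\cong\mathrm{LC}(S'_j,\mathbb F_p)$, where $S'_j=\mathrm{Map}_{U'}(W,S_j)$. The group $U'$ acts freely on $S_j'$, so the stabilizers in $W$ are finite.
3. For finite $K\subset W$, the map $\mathbb F_p\to B^\bullet$ is a $K$-equivariant homotopy equivalence.

To prove the third property, note that $K$ acts freely on $W/U'$. Tensor induction followed by restriction to $K$ is therefore a tensor power with $K$ permuting the factors. This is a functor of the underlying vector space. The map $\mathbb F_p\to Q^\bullet$ is a cosimplicial homotopy equivalence of vector spaces, and every functor preserves cosimplicial homotopies.

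Now consider the double complex
$$\mathrm{LC}\bigl((T')^{i+1},V\otimes B^j\bigr)^W=\mathrm{LC}\bigl((T')^{i+1}\times S'_j,V\bigr)^W.$$
For fixed $i$, it resolves $\mathrm{LC}((T')^{i+1},V)^W$, by the third property and the stalk principle for $W$.

For fixed $j$, it resolves $(V\otimes B^j)^W$, by the stalk principle in the variable $S'_j$. Indeed, the stalk at $K$ is $\mathrm{LC}((T')^{\bullet+1},V)^K$, and a $K$-fixed point of $T'$ contracts this complex onto $V^K$.

So $\mathcal H^*(R_{H,V})$ is the cohomology of $(V\otimes B^\bullet)^W$. It vanishes above degree $d'[W:U']$ by the first property.

*Step 2: $\mathcal H^s(M)=0$ for large $s$, uniformly in $M$.* Say that $M$ has *level $\ge a$* if $M_H=0$ whenever $|H|<p^a$. For large $a$ this forces $\mathcal H^*(M)=0$, by the stalk principle. If $M$ has level $\ge a$, then the kernel and cokernel of
$$M\to\bigoplus_{|H_i|=p^a}R_{H_i,M_{H_i}}$$
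have level $\ge a+1$. The claim follows from Step 1 by descending induction on $a$.

*Step 3: the top degree is at most $d$.* Let $s$ be the largest integer such that the functor $\mathcal H^s$ is nonzero. Then $\mathcal H^s$ is right exact. Suppose that $s>d$.

Say that $M$ has *type $(H,V)$* if $M\subset R_{H,V}$, $M_H=V$, and $M_K=0$ for all finite $K$ not conjugate to $H$. Given any $M$ with a nonzero stalk, choose $H$ of largest order with $M_H\ne0$. The image of $M\to R_{H,M_H}$ has type $(H,M_H)$. The kernel has nonzero stalks at fewer conjugacy classes than $M$. By induction, $\mathcal H^s$ is nonzero on a system of some type $(H,V)$.

For a submodule $V'\subset V$, the system $M\cap R_{H,V'}$ has type $(H,V')$, and the quotient has type $(H,V/V')$. The module $V$ is the union of its finite submodules, and these have trivial composition factors because $W_H$ is pro-$p$. So we may assume $V=\mathbb F_p$.

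Any two systems of type $(H,\mathbb F_p)$ have the same cohomology: compare each with their sum in $R_{H,\mathbb F_p}$, using the stalk principle. It therefore suffices to find one such system with $\mathcal H^s=0$.

Let $U\subset P$ be open, normal and torsion-free of cohomological dimension $d$. Put $L(S)=\mathrm{LC}(S,\mathbb F_p)^U$. Since $U$ acts freely on $T$, we have $\mathcal H^s(L)=H^s_c(U;\mathbb F_p)=0$. The group $\bar U=U\cap N_P(H)$ embeds in $W_H$ as an open normal torsion-free subgroup. Define
$$\theta:L\to R_{H,\mathbb F_p},\qquad(\theta f)(y)=\sum_{w\in \bar U\backslash W_H}f(wy)\quad(y\in S^H).$$
This map is onto on the stalk at $H$, because $\bar U\backslash W_H\to U\backslash P/H$ is injective.

Suppose $y\in S^H$ has finite stabilizer $K\supsetneq H$. Then $N_K(H)/H$ is a nontrivial $p$-group that fixes $y$ and acts freely on $\bar U\backslash W_H$. Hence $(\theta f)(y)=0$.

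The image of $\theta$ therefore has type $(H,\mathbb F_p)$. By right exactness, $\mathcal H^s$ vanishes on it. This is a contradiction. ∎

## 5. The upper bounds

The next proposition follows Henn's philosophy of building $E^{hP}$ from the fixed points of finite subgroups [He]. We need only a retract of a finite tower of modules over them.

**Proposition 5.1.** *Let $P\subset\mathbb S$ be a closed pro-$p$ subgroup of dimension $d$. Then*
$$e(P)\le(d+1)\max\{e(H):H\subset P\text{ finite}\}.$$

*Proof.* Let $\mathcal C$ be the category of $K(n)$-local modules over $R=E^{hP}$. For a profinite $P$-set $S$, put $\mathcal O_P(S)=\mathcal O(\mathbb G\times_PS)$. With $T$ as in §4, let
$$A=\mathcal O_P(T)=\prod_iE^{hH_i},\qquad J=\mathrm{fib}(R\to A).$$
Write $J^s$ for tensor powers over $R$. By (F2), the Amitsur complex of $R\to A$ is $\mathcal O_P(T^{\bullet+1})$. We will show that $J^{d+1}\to R$ is null.

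First, $J^s\to R$ is null for some $s$. Since $P$ acts freely on $\mathbb G$, there is a continuous $P$-map $\mathbb G\to P\to T$. It induces an $R$-algebra map $A\to\mathcal O_P(\mathbb G)=E\otimes R$. So $J\to R$ factors through $I\otimes R$, and the claim follows from $\exp(\mathbf 1)<\infty$.

The category $\mathcal C$ is compactly generated by $R\otimes V$, where $V$ is a finite spectrum of type $n$ [HoS]. The spectral sequence $H^*_c(P;E^*V)\Rightarrow R^*V$ of [DH] has finite terms by (F3), and it has a horizontal vanishing line. So each $R^iV$ is finite. It follows that $[F,R]_{\mathcal C}$ is finite for every compact $F$. Also, every compact $F$ is killed by a power of $p$.

Let $F$ be compact. The functor $S\mapsto[\Sigma^tF,\mathcal O_P(S)]_{\mathcal C}$ has a finite filtration by powers of $p$ whose quotients are coefficient systems. By Proposition 4.1, the $A$-based Adams spectral sequence for maps $F\to R$ has $\mathsf E_2^{s,*}=0$ for $s>d$. Hence a map $F\to R$ that lifts to $J^s$ with $s>d$ also lifts to $J^{s+1}$. Such a map lifts to every $J^s$, so it is null.

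Write $J^{d+1}$ as a filtered colimit of compact objects $F_\alpha$. The groups $[\Sigma^tF_\alpha,R]$ are finite, so their higher derived limits vanish. Thus $[J^{d+1},R]=\lim_\alpha[F_\alpha,R]$. By the previous paragraph, $J^{d+1}\to R$ is null.

So $R$ is a retract of the cofibre of this map. That cofibre is an extension of the $d+1$ objects $J^s\otimes_RA$ with $0\le s\le d$. Each is an $A$-module, and so has exponent at most $\max_i e(H_i)$. Now apply (F1). ∎

**Proof of Theorem A.** Let $P$ be the kernel of $G\cap\mathbb S\to\mathbb F^\times$. It is an open normal pro-$p$ subgroup of $G$. Propositions 3.1 and 5.1 give $e(P)\le(\dim G+1)\nu(G)$. It remains to show that $E^{hG}$ is a retract of $E^{hP}$.

Let $\Delta$ be the image of $G$ in $\mathrm{Gal}(\mathbb F/\mathbb F_p)$. Choose a Teichmüller unit $\omega\in W(\mathbb F)$ whose residue has nonzero $\Delta$-trace. It is a root of unity of order prime to $p$ in $H^0(P;\pi_0E)$, so the Leibniz rule shows that it is a permanent cycle. Lift it to $c\in\pi_0E^{hP}$. The composite
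$$E^{hG}\to E^{hP}\xrightarrow{\ c\ }E^{hP}\xrightarrow{\ \mathrm{tr}\ }E^{hG}$$
is multiplication by $\mathrm{tr}(c)$. The image of $\mathrm{tr}(c)$ in $\pi_0E$ is the unit $[G\cap\mathbb S:P]\cdot\mathrm{Tr}_\Delta(\omega)$. So the composite is an isomorphism on the $\mathsf E_2$-page of (1), and hence an equivalence. ∎

**Proof of Corollary D.** We use the exponent with respect to $E_n$ in the category of $E_n$-local spectra. It has the same formal properties as in (F1). It suffices to bound the exponent of $L_nS^0$.

We first show that for $1\le i\le n$, every $E_i$-module is a retract of an $E_n$-module. By Landweber exactness, $\pi_*(E_i\wedge E_n)$ is even and flat over $\pi_*E_i$. Its reduction modulo the maximal ideal is nonzero because $i\le n$. Choose a basis of this reduction containing 1. Lifting it gives a $K(i)$-equivalence of $E_i$-modules $\bigoplus E_i\to E_i\wedge E_n$. Since $E_i$ is $K(i)$-local, projection to the summand indexed by 1 splits the unit $E_i\to E_i\wedge E_n$ as a map of $E_i$-modules. Hence $M\to M\wedge E_n$ splits for every $E_i$-module $M$.

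The chromatic tower filters $L_nS^0$ with quotients $M_0S^0=H\mathbb Q$ and
$$M_iS^0\simeq M_iS^0\wedge L_{K(i)}S^0\qquad(1\le i\le n).$$
The first has exponent 1. By (F1), $L_{K(i)}S^0$ is a retract of an $e(\mathbb G_i)$-step extension of $E_i$-modules, and so the same holds for $M_iS^0$. Summing over $i$ and applying Theorem A gives the bound. ∎

## 6. The lower bounds

Let $C\subset G\cap\mathbb S$ have order $p$, and let $z$ generate $H^2(C;\mathbb Z)$.

**Lemma 6.1.** *There are classes $\xi\in H^{2j}_c(G;\pi_0E)$, with $j>0$ divisible by an arbitrarily large power of $p$, that restrict to $\pm z^j$ on $C$ and are killed by a differential in (1).*

*Proof.* Choose a finite quotient of $G$ in which $C$ embeds, with index $m$ say. Its regular representation restricts to $m$ copies of the regular representation of $C$. So its Chern class $c_{m(p-1)}$ restricts to $\pm z^{m(p-1)}$.

The image of this Chern class in $H^*_c(G;\pi_0E)$ is killed by some $p^a$. If a power of it survives to $\mathsf E_r$, then the $p^a$-th power of that power survives to $\mathsf E_{r+1}$, by the Leibniz rule. Since $e(G)<\infty$, its $p^b$-th power is a permanent cycle above the vanishing line for all large $b$. It is therefore killed by a differential. ∎

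To bound $\ell(G)$ from below, we map (1) to a spectral sequence in which the image of $\xi$ is nonzero and is not killed by any short differential.

### 6.1. Proof of Theorem B for odd $p$

For all $p$, the upper bound follows from Theorem A and (4). We prove the lower bound for odd $p$ here, and for $p=2$ in §6.2.

Write $C=\langle\sigma\rangle$ and $n=k(p-1)$. The centralizer of $\sigma$ in $D$ is a division algebra of degree $k$ over $\mathbb Q_p(\sigma)$. It therefore contains a cyclic group $\mu$ of order $q-1$. Conjugation by $D^\times$ on $\mathbb S$ is realized in $\mathbb G$. So by Skolem–Noether we may conjugate $G$ and assume that $\mu$ is the Teichmüller subgroup $\mathbb F_q^\times$. It fixes each $v_j$ and scales $u$ by a faithful character.

The nontrivial $\mu$-eigenspaces of $\pi_0E$ generate the ideal
$$\mathfrak a=(u_j:\ 1\le j<n,\ k\nmid j).$$
This ideal is $\sigma$-stable, because $\sigma$ commutes with $\mu$. The $\mu$-invariants of $\pi_*E/\mathfrak a$ lie in degrees divisible by $2(q-1)$, and they include all of $\pi_0E/\mathfrak a$.

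For $1\le i<k$, define the $\mu$-invariant element
$$y_i=u_{i+(p-2)k}\,u^{1-p^i}\in\pi_{2(p^i-1)}E.$$
Let $0\le a\le p-2$. By (2), the element $(\sigma-1)^ay_i$ is a unit multiple of $v_{i+(p-2-a)k}$ modulo $p$, $\mathfrak m^2$ and the $v_j$ of smaller index. These leading indices run once through all $j<n$ with $k\nmid j$.

Hence, after rescaling by powers of $u$, the elements
$$\sigma^ay_i\qquad(1\le i<k,\ \ 0\le a\le p-2)\tag{5}$$
form a basis of $\mathfrak a/\mathfrak m\mathfrak a$ and part of a regular system of parameters. They are thus a regular sequence generating $\mathfrak a\,\pi_*E$. Let $\bar M\in\mathcal D(\mu)$ be the quotient of $E$ by this sequence. Then $\pi_*\bar M=\pi_*E/\mathfrak a$.

Following the construction of equivariant quotients in [HHR], apply the norm from $\mu$ to $C\times\mu$ to the map $E\to E/(y_1,\dots,y_{k-1})$. This gives a map $E\to M$ in $\mathcal D(C\times\mu)$. In $\mathcal D(\mu)$, the object $M$ is the quotient of $E$ by all $\sigma^ay_i$ with $0\le a\le p-1$. So it is the quotient of $\bar M$ by the $k-1$ elements $\sigma^{p-1}y_i$ missing from (5).

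Therefore $M$ has a $\mu$-equivariant filtration, starting with $\bar M$, whose quotients are
$$\Sigma^{m_A}\bar M,\qquad m_A=\sum_{i\in A}(2p^i-1),\qquad A\subset\{1,\dots,k-1\}.$$
For $A\ne\emptyset$ we have $1<m_A\le 2(q-p)/(p-1)\le q-p$.

Let $L=M_{h\mu}$. This is a spectrum with $C$-action, and it receives a $C$-map from $E$. Since $|\mu|$ is prime to $p$, the filtration gives
$$\pi_0L=\pi_0E/\mathfrak a,\qquad \pi_tL=0\quad\text{for }-q\le t<0.$$

Map (1) to the homotopy fixed point spectral sequence of $C$ acting on $L$. The image of $\xi$ in $H^{2j}(C;\pi_0L)$ is nonzero, because it maps to $\pm z^j\ne0$ in $H^{2j}(C;\mathbb F)$. A differential $d_r$ hitting it has source in $H^*(C;\pi_{1-r}L)$, which vanishes for $2\le r\le q$. Hence $\ell(G)>q$. ∎

### 6.2. Proof of Theorem B for $p=2$

Now $p=2$, $q=2^n$ and $C=\{\pm1\}$. Hahn and Shi [HS] compute the $RO(C)$-graded homotopy fixed point spectral sequence of $E$. Its $\mathsf E_2$-page is
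$$\pi_0E[\bar u^{\pm1},\upsilon^{\pm1},a]/(2a).$$
Here $a$ is the Euler class of the sign representation, and $\upsilon$ is the orientation class of twice that representation. The ring $\pi_0E$ and the classes $\bar u$ and $a$ consist of permanent cycles. The differentials are generated by
$$d_{2^{b+1}-1}\bigl(\upsilon^{2^{b-1}}\bigr)=u_b\,\bar u^{2^b-1}a^{2^{b+1}-1}\qquad(1\le b\le n).$$

We record what this says in integer degrees, for large $s$. The group $\mathsf E_2^{s,2t}$ vanishes unless $t-s=2l$ is even. In that case it is $\pi_{2t}E/2$, generated by $\bar u^t\upsilon^la^s$. Let $i$ be the minimum of $n$ and the 2-adic valuation of $l$. Then:

* **(H1)** The permanent cycles are $\mathfrak m_{i+1}\mathsf E_2^{s,2t}$.
* **(H2)** For $0\le b\le i$, the classes killed by differentials of length at most $2^{b+1}-1$ are $\mathfrak m_{b+1}\mathsf E_2^{s,2t}$.

Let $j$ be large and divisible by $2^n$. Then $z^j$ is killed by $d_{2q-1}$ and by no shorter differential. By Lemma 6.1, $\ell(G)\ge2q-1>q$. This completes the proof of Theorem B. ∎

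### 6.3. Proof of Theorem C

Let $g\in\mathbb S$ be the sum of the identity and the Frobenius endomorphism, so that $g(x)=x+x^2+\cdots$. Let $\Lambda=C\times\mathbb Z$ act on $E$, with the generator of $\mathbb Z$ acting by $g$. Take $\xi$ as in Lemma 6.1 for $G=\mathbb G$, with $j$ divisible by a large power of 2.

The idea is that the class killing $z^j$ for the group $C$ cannot be chosen $g$-invariant. The failure of invariance delays the differential.

For $w\ge0$ put
$$X(w)=(\tau_{[-2w,0]}E)^{hC}.$$
These spectra carry an action of $g$, and there are equivariant maps $X(0)\to X(1)\to\cdots$. Set
$$m=-2j,\qquad w_0=2^n-1,\qquad w_1=3\cdot2^{n-1}-3.$$
Then $w_1\ge w_0$. The restriction of $\xi$ to $\Lambda$ is a class
$$\zeta\in H^{2j}(\Lambda;\pi_0E)=\pi_m\bigl(X(0)^{h\mathbb Z}\bigr).$$

We will show that $\zeta$ has nonzero image in $\pi_m(X(w_1)^{h\mathbb Z})$. In the Postnikov description of the spectral sequence for $\Lambda$, this says that $\zeta$ is not killed by differentials of length at most $2w_1+1$. Only odd lengths occur. So it gives $\ell(\mathbb G)\ge2w_1+3=3\cdot2^n-3$.

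*Step 1: the class that kills $z^j$ for $C$.* By §6.2, the image of $\zeta$ in $\pi_mX(w_0)$ is zero. Choose a nullhomotopy. Projecting it to the bottom Postnikov layer gives a class
$$y\in H^{2j-2w_0-1}(C;\pi_{-2w_0}E)=\pi_{-2w_0}E/2$$
with $d_{2q-1}y=z^j$. At this position $l=2^{n-1}-j$, so $i=n-1$. By (H1), $y$ is a generator. Write $y=c\,v_n^{-1}$ with $c\in(\pi_0E)^\times$.

Consider the one-dimensional $\mathbb F$-vector space
$$\mathcal L=\mathfrak m y/(\mathfrak m_{n-1}+\mathfrak m^2)y.$$
The element $g$ lies in a pro-2 subgroup of $\mathbb S$. It therefore acts trivially on $\mathcal L$ and on the line $\mathfrak m/(\mathfrak m_{n-1}+\mathfrak m^2)$. It also fixes $W(\mathbb F)$, so $gc\equiv c$ modulo $\mathfrak m_{n-1}+\mathfrak m^2$. Formula (2), with $k=1$ and applied to $v_n$, now shows that
$$(g-1)y\in\mathfrak m y\quad\text{has nonzero image in }\mathcal L.\tag{6}$$

*Step 2: the obstruction.* For any spectrum $X$ with an action of $g$ there is a natural exact sequence
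$$\pi_{m+1}X\xrightarrow{g-1}\pi_{m+1}X\xrightarrow{\ \delta\ }\pi_m(X^{h\mathbb Z})\to\pi_mX.$$
Represent $\zeta$ by a map $f:S^m\to X(0)$ together with a nullhomotopy of $(g-1)f$. In $X(w_0)$, applying $g-1$ to the nullhomotopy chosen in Step 1 gives a second nullhomotopy of $(g-1)f$.

The difference of the two is a class $\epsilon\in\pi_{m+1}X(w_0)$, and $\delta\epsilon$ is the image of $\zeta$. Projection to the bottom Postnikov layer collapses $X(0)$, so it takes $\epsilon$ to $(g-1)y$. It remains to show that the image of $\epsilon$ in $\pi_{m+1}X(w_1)$ is not in the image of $g-1$.

*Step 3: a $g$-invariant homomorphism detecting $\epsilon$.* Filter $\pi_{m+1}X(w_1)$ by the images of the groups $\pi_{m+1}X(w)$. The quotient at stage $w$ is a subquotient $Z_w/B_w$ of $H^{2j-2w-1}(C;\pi_{-2w}E)$. Here $Z_w$ consists of the cycles for all differentials of length at most $2w+1$. The subgroup $B_w$ consists of the classes killed by differentials of length at most $2(w_1-w)+1$.

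For $w\ge w_0$, the group $Z_w$ consists of the permanent cycles. The cohomology group vanishes unless $w$ is odd. If $w=2l'-1$, then $l=l'-j$.

Suppose $w_0<w\le w_1$ with $w=2l'-1$. Then $2\cdot2^{n-2}<l'<3\cdot2^{n-2}$. So the 2-adic valuation $i$ of $l'$ is less than $n-2$, and $l'\le3\cdot2^{n-2}-2^i$. This gives
$$2(w_1-w)+1\ge2^{i+2}-3\ge2^{i+1}-1.$$
By (H1) and (H2), $Z_w=B_w$.

For $w=w_0$ we have $i=n-1$ and $2(w_1-w_0)+1=2^n-3$. So $Z_{w_0}=\mathfrak m y$ and $B_{w_0}=\mathfrak m_{n-1}y$.

Thus every element of $\pi_{m+1}X(w_1)$ comes from $X(w_0)$, and we obtain a $g$-equivariant homomorphism
$$\pi_{m+1}X(w_1)\to\mathfrak m y/\mathfrak m_{n-1}y\to\mathcal L.$$
It kills the image of $g-1$, because $g$ acts trivially on $\mathcal L$. It does not kill the image of $\epsilon$, by (6). This proves $\ell(\mathbb G)\ge3\cdot2^n-3$.

Finally, let $n$ be odd. By (F6), the only nontrivial finite 2-subgroup of $\mathbb S$ is $C$. The Duan–Li–Shi conjecture therefore asserts a strong vanishing line at $n^2+2^{n+1}-1$, so that no differential is longer than this. For $n\ge5$ we have $2^n>n^2+2$, and hence
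$$3\cdot2^n-3>n^2+2^{n+1}-1.$$
For example, at height 5 the conjectured bound is 88, while there is a nonzero differential of length at least 93. ∎

## References

[B+] I. Bobkova, A. Lachmann, A. Li, A. Lima, V. Stojanoska, A. Y. Zhang, *Bounding the $K(p-1)$-local exotic Picard group at $p>3$*, arXiv:2403.15572.

[BD] M. Behrens, D. G. Davis, *The homotopy fixed point spectra of profinite Galois extensions*, Trans. Amer. Math. Soc. 362 (2010).

[Da] D. G. Davis, *Homotopy fixed points for $L_{K(n)}(E_n\wedge X)$ using the continuous action*, J. Pure Appl. Algebra 206 (2006).

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-$p$ groups*, 2nd ed., Cambridge University Press, 1999.

[DH] E. S. Devinatz, M. J. Hopkins, *Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups*, Topology 43 (2004).

[DLS] Z. Duan, G. Li, X. D. Shi, *Vanishing lines in chromatic homotopy theory*, arXiv:2204.08600.

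[D+] Z. Duan, H. J. Kong, G. Li, Y. Lu, G. Wang, *$RO(G)$-graded homotopy fixed point spectral sequence for height 2 Morava $E$-theory*, arXiv:2209.01830.

[DQ] D. G. Davis, G. Quick, *Profinite and discrete $G$-spectra and iterated homotopy fixed points*, Algebr. Geom. Topol. 16 (2016).

[He] H.-W. Henn, *On finite resolutions of $K(n)$-local spheres*, in *Elliptic cohomology*, London Math. Soc. Lecture Note Ser. 342, 2007.

[HHR] M. A. Hill, M. J. Hopkins, D. C. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).

[HMS] D. Heard, A. Mathew, V. Stojanoska, *Picard groups of higher real $K$-theory spectra at height $p-1$*, arXiv:1511.08064.

[HoS] M. Hovey, N. P. Strickland, *Morava $K$-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999).

[HS] J. Hahn, X. D. Shi, *Real orientations of Lubin–Tate spectra*, Invent. Math. 221 (2020), arXiv:1707.03413.

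[La] M. Lazard, *Groupes analytiques $p$-adiques*, Publ. Math. IHÉS 26 (1965).

[M1] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).

[M2] A. Mathew, *Examples of descent up to nilpotence*, arXiv:1701.01528.

[Mo] I. Mor, *Picard and Brauer groups of $K(n)$-local spectra via profinite Galois descent*, arXiv:2306.05393.

[Q] G. Quick, *Continuous homotopy fixed points for Lubin–Tate spectra*, arXiv:0911.5238.

[R1] D. C. Ravenel, *Complex cobordism and stable homotopy groups of spheres*, 2nd ed., AMS Chelsea, 2004.

[R2] D. C. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Studies 128, 1992.

[Ro] J. Rognes, *Galois extensions of structured ring spectra*, Mem. Amer. Math. Soc. 192 (2008).

[Sy] P. Symonds, *Permutation complexes for profinite groups*, Comment. Math. Helv. 82 (2007).
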